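# Complete Calabi–Yau metrics on complexified symmetric and primitive homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a complex semisimple symmetric space of any rank, every Ricci-flat Kähler metric with an invariant potential is complete and has Euclidean volume growth. For semisimple groups, completeness was conjectured by Bielawski in 2003. We prove the same for the complexification of every primitive homogeneous space of a compact semisimple group, and we show that such metrics exist in all these cases. No asymptotic model is used. The starting point is the observation of Delcroix and Hultgren that reflection-invariant optimal transport preserves Weyl chambers.

## 1. Introduction

Let $K$ be a compact Lie group, not necessarily connected, with semisimple Lie algebra $\mathfrak k$. Let $L$ be a closed subgroup such that $M=K/L$ is connected, of dimension $n\ge2$. Put $G=K^{\mathbb C}$, $H=L^{\mathbb C}$ and $X=G/H$. Then $X$ is an affine manifold diffeomorphic to $TM$, and $M$ is the fixed set of complex conjugation $\sigma:X\to X$. "Invariant" will mean $K$-invariant, and "psh" plurisubharmonic. We consider two cases.

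* **(S)** $K$ is connected and $(K,L)$ is a symmetric pair, possibly reducible.
* **(P)** $M$ is *primitive*: no $\operatorname{Ad}L$-invariant subalgebra lies strictly between $\mathfrak l$ and $\mathfrak k$.

Case (P) contains the irreducible symmetric spaces and, more generally, the isotropy irreducible spaces [Wo], such as the Berger space $SO(5)/SO(3)$. It also contains $SO(2m+1)/SO(3)$, for the irreducible representation and $m\ge4$ [Dy]. There the orbits of a Borel subgroup have codimension at least $m^2-3$ in $X$, so $X$ is far from being a spherical $G$-variety.

**Theorem A.** *Assume (S) or (P). Let $u$ be a smooth invariant strictly psh function on $X$ such that $dd^cu$ is Ricci-flat. Then this metric is complete, and it has Euclidean volume growth: for some $c>0$, balls of radius $\rho$ have volume at least $c\rho^{2n}$.*

No assumption is made at infinity. If $H^2(M,\mathbb R)=0$, for instance if $M$ is a group, every invariant Kähler form has an invariant potential, because $X$ is Stein.

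**Theorem B.** *Assume (S) or (P). Then such a function $u$ exists, and it can be chosen $\sigma$-invariant.*

**Corollary C.** *If $M$ is symmetric or isotropy irreducible, every invariant Riemannian metric on $M$ extends to a complete Ricci-flat Kähler metric on $X$, of Euclidean volume growth, for which $\sigma$ is an isometry.*

### Previous results

Complete Ricci-flat Kähler metrics were constructed by Stenzel [St] in rank one and by Biquard–Gauduchon [BG] on Hermitian symmetric spaces. Rank two was settled by Biquard–Delcroix [BD] and Nghiem [Ng1], by gluing asymptotic models. The higher rank problem is raised in [BD]. There is also an early preprint of Azad and Kobayashi [AK] on this subject, which I have not been able to consult; the later papers treat the problem as open.

Bielawski [Bi1, Bi2] constructed invariant Ricci-flat Kähler metrics on simple groups and on irreducible symmetric spaces of any rank, with no control at infinity. In [Bi1, §1] he states that he expects the metrics on groups to be complete, but was unable to prove it. He also asks which Riemannian manifolds have a complete Ricci-flat Kähler extension. Theorem A proves his conjecture, and Corollary C answers his question for the spaces above.

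Very recently, Liu [Liu] constructed a complete Calabi–Yau metric from any given degeneration of an affine Calabi–Yau variety, by a negative valuation, to a Ricci-flat Kähler cone. Together with Nghiem's stability criterion for spherical cones [Ng2], this offers another route to existence in case (S). It does not give Theorem A, which concerns arbitrary invariant solutions. It also requires the cone as input, and to my knowledge no such cone was known for general primitive spaces.

We do not address uniqueness, and we do not identify the tangent cones at infinity.

### Method

On a symmetric space, the Ricci-flat equation restricts to a maximal flat as
$$\det D^2u\,\prod_{\alpha>0}\langle\alpha,\nabla u\rangle^{m_\alpha}=C\prod_{\alpha>0}(\sinh\alpha)^{m_\alpha}$$
for suitably normalized roots [BD]. Thus $\nabla u$ is a monotone transport map between two reflection-invariant measures. Delcroix and Hultgren [DH, Proposition 3.1] observed, in work on the SYZ conjecture, that comparing a point with its mirror image forces such a transport to preserve Weyl chambers.

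We use this to trap every sublevel set of $u$, at each of its boundary points, by the support function of a Weyl polytope. These support functions extend to a compact family of psh functions on $X$, which we call gauges. In case (P) there is no reflection group, and we build gauges from representations of $K$ instead. Gauges give the bound $|\mu|\le Cu(\log u)^C$ for the moment map $\mu$. A Kähler version of Pogorelov's interior estimate then controls the metric.

## 2. Preliminaries

Give $\mathfrak k$ the negative of its Killing form and an orthonormal basis $(\xi_j)$. Put $\mathfrak m=\mathfrak l^\perp$. In both cases,
$$L\text{ fixes no nonzero vector of }\mathfrak m. \tag{1}$$
Indeed, in case (S) such a vector would be central, and in case (P) it would span with $\mathfrak l$ an intermediate subalgebra.

Theorem A is unaffected by finite covers. So in case (S) we assume, until the end of Section 6, that $M$ is simply connected. Then $L$ is connected and $X=X_1\times\dots\times X_s$ is a product of irreducible factors. In Sections 2–4, the positive constants $c,C$ depend only on $(K,L)$.

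### 2.1. The geometry of $X$

For $g=k\exp(i\xi)\in G$ with $k\in K$ and $\xi\in\mathfrak k$, put $|g|=|\xi|$. The symmetric space $Y=K\backslash G$ is a Hadamard manifold. Its geodesics are $t\mapsto K\exp(it\xi)g$, and the distance from $Kg$ to $Kg'g$ is $|g'|$. Invariant functions on $X$ are the same as $H$-invariant functions on $Y$.

Put $B(x,\varepsilon)=\{gx:|g|\le\varepsilon\}$. Call $f$ *1-Lipschitz* if $|f(gx)-f(x)|\le|g|$ for all $g,x$.

Let $o$ be the base point of $X$. Mostow's map $K\times_L\mathfrak m\to X$, $[k,\xi]\mapsto k\exp(i\xi)o$, is a diffeomorphism. Set
$$d(k\exp(i\xi)o)=|\xi|\quad(\xi\in\mathfrak m),\qquad T_r=\{d<r\},\qquad \psi=\sqrt{1+d^2}.$$
On $Y$, the function $d$ is the distance to the totally geodesic submanifold $K\backslash KH$. Hence $d$ and $\psi$ are 1-Lipschitz.

Mostow's map identifies $X$ with $TM$ carrying its adapted complex structure [Sz]. Therefore $d$ is psh and $d^2$ is smooth and strictly psh [LS]. It follows that $\psi$ is smooth and strictly psh.

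A *ray* is a curve $k\exp(it\xi)o$, $t\ge0$, with $\xi\in\mathfrak m$ a unit vector. We write $\partial_r$ for the derivative along rays.

Since $H$ acts on $\mathfrak g/\mathfrak h$ with determinant $\pm1$, there is a $G$-invariant measure $dV$ on $X$ which is locally the squared modulus of a holomorphic volume form. We write $\operatorname{Vol}$ for $dV$-volume.

### 2.2. Moment maps

Let $V_\xi$ be the vector field generated by $\xi\in\mathfrak k$, and $V_j=V_{\xi_j}$. Let $d^cf=-df\circ J$. For a smooth invariant function $f$, define $\mu^f:X\to\mathfrak k$ by $\mu^f_\xi=\langle\mu^f,\xi\rangle=(JV_\xi)f$. Cartan's formula gives $\iota_{V_\xi}dd^cf=d\mu^f_\xi$. Hence
$$dd^cf(V_\xi,JV_\xi)=(JV_\xi)^2f,\qquad dd^cf(V_\xi,V_\eta)=\pm\mu^f_{[\xi,\eta]}. \tag{2}$$
The same formulas hold for left $K$-invariant functions on $G$.

By (1), $\mu^f$ vanishes on $M$. Together with (2), this shows:

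> Invariant psh functions are convex along the curves $t\mapsto\exp(it\xi)x$ and nondecreasing along rays.

This extends to locally bounded invariant psh functions, by convolution over $G$ with kernels depending only on $|g|$.

A *potential* is a smooth invariant strictly psh function $u$ with $u(o)=0$, defined either on $X$ or on a closed tube $\overline T_j$. In the second case we require $u$ to be constant on $\partial T_j$. Write $\omega=dd^cu$ and $\mu=\mu^u$.

We only consider levels $0<h<\sup u$. The set $S_h=\{u<h\}$ is then relatively compact and strictly pseudoconvex. Let $r(h)$ and $R(h)$ be the minimum and maximum of $d$ on $\partial S_h$, so that $T_{r(h)}\subset S_h\subset T_{R(h)}$. By convexity,
$$|\mu|\ge\partial_ru\ge u/d>0\quad\text{off }M. \tag{3}$$

For the metric $\omega$ we have $\nabla\mu_\xi=JV_\xi$ and $\iota_{\nabla u}\omega=d^cu$. Therefore
$$\text{the time-}s\text{ flow of }\nabla u\text{ multiplies both }\omega\text{ and }\mu\text{ by }e^s. \tag{4}$$
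This gives a Duistermaat–Heckman formula.

**Lemma 1.** *There is $c_0>0$, independent of the potential, such that for all $t>0$*
$$\int_{S_h\cap\{|\mu|<t\}}\omega^n\le c_0t^n,$$
*with equality if $|\mu|\ge t$ on $\partial S_h$.*

*Proof.* The backward flow of $\nabla u$ preserves $S_h$. By (4), the integral divided by $t^n$ is nonincreasing in $t$, and it is constant for $t\le\min_{\partial S_h}|\mu|$. It remains to find its limit as $t\to0$.

On $T_oX=\mathfrak m\oplus i\mathfrak m$ the metric is $A\oplus A$ for a positive definite $A$, and $d\mu(i\zeta)=A\zeta$. So the Riemannian volume density along $M$ is $\det A$. Each normal slice of $S_h\cap\{|\mu|<t\}$ has Euclidean volume asymptotic to $b_nt^n/\det A$, where $b_n$ is the volume of the unit ball. The limit is $n!\,b_n\operatorname{vol}(M)$, which does not depend on $A$. ∎

**Lemma 2.** *$\operatorname{Vol}(T_r)\ge e^{cr}$ for all large $r$.*

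*Proof.* Let $\mathcal D=\sum_j(JV_j)^2$. By (2) and the Cauchy–Schwarz inequality for the metric $dd^c\psi$, we have $\mathcal D\psi\ge|\mu^\psi_{[\xi_i,\xi_j]}|$ for all $i,j$. Since $[\mathfrak k,\mathfrak k]=\mathfrak k$, this gives $\mathcal D\psi\ge c|\mu^\psi|\ge c\,d/\psi$. Also $\mathcal D\psi>0$ everywhere, so $\mathcal D\psi\ge c$ on $X$.

The fields $JV_j$ preserve $dV$. Integrating by parts against $\min\{1,(a+1-\psi)_+\}$ gives
$$c\operatorname{Vol}\{\psi\le a\}\le\int_{\{a<\psi<a+1\}}|\mu^\psi|^2dV\le\operatorname{Vol}\{a<\psi<a+1\}.$$
Iterating this inequality proves the lemma. ∎

## 3. The shape of sublevel sets

A *gauge* is an invariant, 1-Lipschitz, psh function $\varphi$ on $X$ such that
$$\varphi(o)=0,\qquad \max_{\overline T_t}\varphi\ge c_*t^2\quad(0<t\le1). \tag{5}$$
Here $c_*\in(0,1]$ is a constant fixed in §3.2; in case (S) one can take $c_*=1$. Gauges are nonnegative. By Arzelà–Ascoli, they form a compact set for locally uniform convergence.

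**Proposition 3.** *Let $u$ be a potential, $S=S_h$ and $R=R(h)$.*

*(a) For every $y\in X\setminus S$ there is a gauge $\varphi$ with $\varphi\le\varphi(y)$ on $S$.*

*(b) Suppose $r(h)>2$. Then for every $x\in S$ there is $x'\in B(x,C)$ with $B(x',1/R)\subset S$. Moreover $\operatorname{Vol}(S)\ge ce^{cR}$.*

*(c) If $M$ is irreducible symmetric or, more generally, primitive, then $R\le\max\{1,r(h)/\kappa\}$ for a constant $\kappa\in(0,1]$ depending only on $(K,L)$.*

Gauges are nondecreasing along rays, so it suffices to prove (a) for $y\in\partial S$.

### 3.1. Symmetric spaces: the reflection argument

Let $\mathfrak a\subset\mathfrak m$ be a maximal abelian subspace, $W$ the Weyl group and $\mathfrak a^+$ a closed chamber. Identify $\xi\in\mathfrak a$ with $\exp(i\xi)o$. Every $K$-orbit meets $\mathfrak a^+$ exactly once. By Azad–Loeb [AL], restriction to $\mathfrak a$ is a bijection from smooth invariant psh functions to smooth $W$-invariant convex functions.

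For smooth invariant $f$ and $\xi\in\mathfrak a$, the vector $\mu^f(\xi)$ is the Euclidean gradient of $f|_{\mathfrak a}$. To see this, note that for $\zeta\in\mathfrak l$ the element $\cos(\operatorname{ad}\xi)\zeta+i\sin(\operatorname{ad}\xi)\zeta$ lies in the complex isotropy algebra of the point. So $\mu^f(\xi)$ is orthogonal to its real and imaginary parts. For regular $\xi$ these span the orthogonal complement of $\mathfrak a$ in $\mathfrak k$, and the general case follows by continuity.

Now we apply the argument of [DH]. Let $p=\mu(\xi)$, and let $s_\alpha$ be the reflection in a root $\alpha$. The gradient of $u|_{\mathfrak a}$ is monotone and sends $s_\alpha\xi$ to $s_\alpha p$. Thus
$$0\le\langle p-s_\alpha p,\ \xi-s_\alpha\xi\rangle=4\langle\alpha,p\rangle\langle\alpha,\xi\rangle/|\alpha|^2 .$$
Using this for regular $\xi$, and then continuity, we get
$$\mu(\mathfrak a^+)\subset\mathfrak a^+. \tag{6}$$

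For a unit vector $\nu\in\mathfrak a^+$, let $\varphi_\nu(\eta)=\max_{w\in W}\langle w\nu,\eta\rangle$ be the support function of the Weyl polytope $\operatorname{Conv}(W\nu)$. It equals $\langle\nu,\cdot\rangle$ on $\mathfrak a^+$. It is a uniform limit of smooth, $W$-invariant, 1-Lipschitz convex functions. So it extends to an invariant 1-Lipschitz psh function on $X$. Its maximum on $\overline T_t$ is $t$, so it is a gauge.

*Proof of (a).* We may take $y=\xi\in\partial S\cap\mathfrak a^+$. By (6), $\nu=\mu(\xi)/|\mu(\xi)|$ lies in $\mathfrak a^+$. By convexity, every $\eta\in S\cap\mathfrak a^+$ satisfies
$$\varphi_\nu(\eta)=\langle\nu,\eta\rangle\le\langle\nu,\xi\rangle=\varphi_\nu(\xi). \tag{7}$$

*Proof of (c).* The fundamental weights of an irreducible root system have positive inner products. Hence, for some $\kappa>0$,
$$\langle\nu,\eta\rangle\ge\kappa|\nu||\eta|\qquad(\nu,\eta\in\mathfrak a^+). \tag{8}$$
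Apply (7) with $|\xi|=r(h)$ to get $\kappa R\le r(h)$.

*Proof of (b).* We may take $x\in S\cap\mathfrak a$. Put $x'=(1-1/R)x\in B(x,1)$. Suppose $y\in B(x',1/R)\setminus S$, and take $\varphi_\nu$ as in (a). Then $a=\varphi_\nu(y)\ge2$, since $\overline T_2\subset S$. But homogeneity and the Lipschitz bound give $a\le(1-1/R)a+1/R$, that is, $a\le1$. So $B(x',1/R)\subset S$.

Write $\mathfrak a=\bigoplus\mathfrak a_i$ and $W=\prod W_i$ according to the irreducible factors. The convex $W$-invariant set $S\cap\mathfrak a$ contains a point with a component $\eta\in\mathfrak a_i$ of length at least $R/(2\sqrt s)$. Averaging over the other factors of $W$ shows that $\eta\in S$. By (8), $\operatorname{Conv}(W_i\eta)$ contains the ball of radius $cR$ about $0$ in $\mathfrak a_i$.

Taking midpoints with points of $\overline T_2\cap\mathfrak a$, we see that $S$ contains the product of the tube of radius $cR/2$ in $X_i$ with the unit tube in the product of the other factors. Lemma 2 for $X_i$ gives the volume bound for large $R$. For bounded $R$ it follows from $T_2\subset S$. ∎

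### 3.2. Primitive spaces

*Proof of (a).* Embed $X$ equivariantly as a closed subvariety of a $G$-module $\mathbb C^q$. Let $y'\notin\overline S$ be close to $y\in\partial S$. The set $\overline S$ is a sublevel set of a psh exhaustion of $X$ or of the Runge domain $T_j$. So it is holomorphically convex in $X$ [Hö, §5.2], and there is a polynomial $f$ with $\sup_S|f|\le1<|f(y')|$.

Define $F_m:X\to L^2(K)$ by $F_m(x)(k)=f(kx)^m$, using the Haar probability measure. This map is holomorphic, and equivariant for the right regular representation. Its image spans a subrepresentation of dimension $O(m^q)$. We have $|F_m|\le1$ on $S$, while $|F_m(y')|$ grows exponentially in $m$.

Decompose this subrepresentation into eigenspaces of the Casimir operator $-\sum\xi_j^2$. For large $m$, some component $\Phi$ of $F_m$ satisfies
$$\sup_S|\Phi|\le1<|\Phi(y')|.$$
It is $G$-equivariant, hence nowhere zero. Let $\lambda^2$ be its Casimir eigenvalue. Since $\Phi$ is not constant, $\lambda\ge\lambda_0$, where $\lambda_0^2$ is the least positive eigenvalue of the Laplacian of $K$. Put
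$$\varphi=\lambda^{-1}\log\big(|\Phi|/|\Phi(o)|\big).$$
This function is invariant and psh, and $\varphi\le\varphi(y')$ on $S$. It is 1-Lipschitz because each $\xi\in\mathfrak k$ acts with operator norm at most $\lambda|\xi|$.

We check (5). The unit vector $v=\Phi(o)/|\Phi(o)|$ is killed by $\mathfrak l$, so some unit $\xi\in\mathfrak m$ has $|\xi v|^2\ge\lambda^2/n$. Let $\tau$ be a random variable whose law is the spectral measure at $v$ of the Hermitian operator $i\xi/\lambda$. Then $|\tau|\le1$ and $\mathbb E\tau^2\ge1/n$. Also $\mathbb E\tau=0$, since $\mu^\varphi(o)=0$.

Hence $\mathbb E\tau_+=\frac12\mathbb E|\tau|\ge\frac1{2n}$, and so $\mathbb P(\tau\ge\frac1{4n})\ge\frac1{4n}$. With $a=t\lambda/(2n)$ we obtain
$$2\lambda\,\varphi(\exp(it\xi)o)=\log\mathbb Ee^{2t\lambda\tau}\ge\log\Big(1+\frac{e^a-1-a}{4n}\Big)\ge c\min\{a,a^2\}.$$
As $\lambda\ge\lambda_0$, this gives (5) with a constant $c_*$ depending only on $(K,L)$. Finally let $y'\to y$ and use the compactness of the set of gauges. ∎

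The next lemma replaces the acuteness (8) of the Weyl chamber. We use two known facts.

* **Convex sets** [CG, §1]. A nonempty closed convex subset of a Hadamard manifold is the closure of its relative interior $N$, which is a totally geodesic submanifold. At a relative boundary point, the initial vectors of the geodesics entering $N$ form a nonempty convex cone, open in its linear span.
* **Analytic discs** [HT]. If a smooth generic real submanifold of a complex manifold has nonzero Levi form at a point, then arbitrarily near that point there are analytic discs with boundary in the submanifold which are not contained in it.

**Lemma 4.** *In case (P) there is $\kappa\in(0,1]$ such that every gauge is at least $\kappa$ on $\partial T_1$.*

*Proof.* By compactness, it suffices to show that a gauge $\varphi$ has no zero off $M$. Suppose it has one. The zero set of $\varphi$ in $Y$ is closed, convex and $H$-invariant, and contains the base point $e$. Let $N$ be its relative interior.

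We claim that $e\in N$. Otherwise, consider the $L$-invariant, relatively open convex cone in $T_eY=\mathfrak k$ of directions entering $N$. Averaging over $L$ gives an $L$-fixed vector in this cone. By (1) it lies in $\mathfrak l$. So $N$ meets the orbit $eH$, and $e\in N$ after all.

Let $\mathfrak k'=T_eN$. This is an $\operatorname{Ad}L$-invariant subspace containing $\mathfrak l$. It is larger than $\mathfrak l$, because $\varphi$ vanishes on an initial segment of a ray.

Near the identity, $\Sigma=\{g\in G:\varphi(go)=0\}$ coincides with $K\exp(i\mathfrak k')$. This is a generic submanifold, whose complex tangent space at the identity is $\mathfrak k'+i\mathfrak k'$. By the maximum principle, every analytic disc with boundary in $\Sigma$ lies in $\Sigma$. So the Levi form of $\Sigma$ vanishes at the identity.

For $\zeta\perp\mathfrak k'$, the left $K$-invariant function $f(k\exp i\eta)=\langle\zeta,\eta\rangle$ vanishes on $\Sigma$ near the identity. By (2), at the identity,
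$$0=dd^cf(V_\xi,V_\eta)=\pm\langle\zeta,[\xi,\eta]\rangle\qquad(\xi,\eta\in\mathfrak k').$$
Thus $\mathfrak k'$ is a subalgebra, and $\mathfrak k'=\mathfrak k$ by primitivity. Then $\varphi$ vanishes near $M$, contradicting (5). ∎

*Proof of (b) and (c).* By Lemma 4 and convexity, on $\{d\ge1\}$ every gauge satisfies $\varphi\ge\kappa d$ and has slope at least $\kappa$ along rays. Apply (a) at a point $y\in\partial S$ with $d(y)=r(h)$. Since $\varphi(y)\le r(h)$, we get (c). The volume bound in (b) follows from (c) and Lemma 2.

Let $x\in S$. If $d(x)<1+2/\kappa$, let $x'\in M$ be the initial point of a ray through $x$. Then $B(x',1)\subset\overline T_2\subset S$. Otherwise, obtain $x'$ by moving $x$ inward by $2/\kappa$ along its ray. For $y\in B(x',1)$, every gauge satisfies $\varphi(y)\le\varphi(x)-1$. So $y\in S$ by (a). ∎

## 4. A priori estimates

In this section $u$ is a potential solving
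$$(dd^cu)^n=dV. \tag{9}$$

**Proposition 5.** *If $r(h)>2$, then*
$$\operatorname{Vol}(S_h)\le CR(h)^Ch^n\qquad\text{and}\qquad R(h)\le C\log(2+h).$$

*Proof.* Write $S=S_h$ and $R=R(h)$, and let $S'=\{y:B(y,\frac1{2R})\subset S\}$. Since $0\le u<h$ on $S$, convexity gives $|\mu|<2Rh$ on $S'$. By Lemma 1, $\operatorname{Vol}(S')\le c_0(2Rh)^n$.

Let $x\in S$, and take $x'=gx$ with $|g|\le C$ as in Proposition 3(b). Then $g'gx\in S'$ whenever $|g'|\le\frac1{2R}$. So within the fixed compact set $\Gamma=\{\gamma\in G:|\gamma|\le C+1\}$, the elements with $\gamma x\in S'$ have Haar measure at least $cR^{-\dim\mathfrak k}$. By Fubini's theorem and the $G$-invariance of $dV$,
$$cR^{-\dim\mathfrak k}\operatorname{Vol}(S)\le\int_\Gamma\operatorname{Vol}(\gamma^{-1}S')\,d\gamma\le C\operatorname{Vol}(S').$$
This proves the first bound. Comparing it with $\operatorname{Vol}(S)\ge ce^{cR}$ proves the second. ∎

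The next estimate plays the role of Alexandrov's maximum principle. We use Błocki's inequality [Bł] in the following form. Let $v,w,f\le0$ be bounded psh functions on a relatively compact strictly pseudoconvex domain $\Omega$, with $v\to0$ at $\partial\Omega$. Then
$$\int_\Omega(-v)^n\,dd^cw\wedge(dd^cf)^{n-1}\le n!\,\|f\|_\infty^{n-1}\int_\Omega(-w)(dd^cv)^n. \tag{10}$$
Its proof consists of $n$ integrations by parts, using $dd^c(-v)^k\ge-k(-v)^{k-1}dd^cv$, and is the same in a Stein manifold as in $\mathbb C^n$.

**Proposition 6.** *If $r(h)>2$ and $2h<\sup u$, then $|\mu|\le Ch\,(\log(2+h))^C$ on $S_h$.*

*Proof.* Put $\Omega=S_{2h}$ and $R=R(2h)$, and fix $x\in S_h$. Let $\varepsilon>0$ be the least number such that $B(x,\varepsilon)$ contains a point $y\notin\Omega$. Convexity gives $|\mu(x)|\le2h/\varepsilon$. By Proposition 5, it suffices to prove $\varepsilon\ge cR^{-C}$.

Take a gauge $\varphi$ with $w:=\varphi-\varphi(y)\le0$ on $\Omega$. Then $w(x)\ge-\varepsilon$. Choose a compact invariant neighbourhood $E\subset S_h$ of $x$ on which $w\ge-2\varepsilon$.

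Let $v$ be the relative extremal function of $E$ in $\Omega$. This is the regularized supremum of the nonpositive psh functions on $\Omega$ that are at most $-1$ on $E$. It is invariant, $-1\le v\le0$, $v(x)=-1$, and $(dd^cv)^n$ is supported on $E$ [BT].

By definition $v\ge(u-2h)/h$. Hence $v\to0$ at $\partial\Omega$, and the comparison principle [BT] and Proposition 5 give
$$\int_\Omega(dd^cv)^n\le h^{-n}\operatorname{Vol}(\Omega)\le CR^C.$$

Since $v$ is nondecreasing along rays, $v=-1$ on $M$. Since it is convex along rays and $\overline T_2\subset\Omega$, we have $v\le-\frac12$ on $T_1$. Apply (10) with $f=\psi-\sup_\Omega\psi$, for which $\|f\|_\infty\le R$. We get
$$\int_{T_1}dd^c\varphi\wedge(dd^c\psi)^{n-1}\le CR^C\varepsilon .$$

The left side is bounded below by a positive constant independent of the gauge. Otherwise, by compactness, some gauge would be harmonic on $T_1$ for the metric $dd^c\psi$. Having an interior minimum at $o$, it would vanish on $T_1$, contradicting (5). ∎

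The last estimate adapts Pogorelov's argument for the real Monge–Ampère equation. Killing fields replace the coordinate directions.

**Proposition 7.** *For every $\xi\in\mathfrak k$ and every level $h$,*
$$(h-u)\,|V_\xi|_\omega^2\le2(n+1)\sup_{S_h}\mu_\xi^2\quad\text{on }S_h.$$

*Proof.* Assume $V_\xi\not\equiv0$. Write $JV_\xi=Z+\bar Z$ with $Z$ holomorphic. Use the Hermitian metric $(u_{i\bar j})$ and its Laplacian $\square=u^{i\bar j}\partial_i\partial_{\bar j}$, so that $\square u=n$.

By invariance, $f=Zu=\mu_\xi/2$ is real. We have $f_{\bar j}=Z^iu_{i\bar j}$. Put
$$Q=|Z|^2=|\partial f|^2=\tfrac14|V_\xi|_\omega^2,\qquad m=\sup_{S_h}|f|>0.$$
Since $JV_\xi=\nabla\mu_\xi$ preserves $\omega^n=dV$, we have $\square f=0$.

The function
$$F=\log(h-u)+\log Q+\frac{f^2}{2m^2}$$
attains its maximum at a point of $S_h$ where $Q>0$. Choose normal coordinates there with $Z=\sqrt Q\,\partial_1$ at the point. At this point,
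$$u_1=f/\sqrt Q,\qquad f_j=0\ \ (j\ge2),\qquad Q_i=\sqrt Q\,f_{i\bar1}.$$
As the metric is Ricci-flat, Bochner's formula gives $\square Q=|\nabla Z|^2=\sum_{i,j}|f_{i\bar j}|^2$. The matrix $(f_{i\bar j})$ is Hermitian, so
$$\square\log Q=\frac1Q\sum_i\sum_{j\ge2}|f_{i\bar j}|^2\ge\frac1Q\sum_{j\ge2}|f_{j\bar1}|^2=\sum_{j\ge2}\frac{|Q_j|^2}{Q^2}=\sum_{j\ge2}\frac{|u_j|^2}{(h-u)^2}.$$
The last equality uses $F_j=0$. These terms cancel the corresponding terms of $\square\log(h-u)$, and we are left with
$$0\ge\square F\ge-\frac n{h-u}-\frac{f^2}{Q(h-u)^2}+\frac Q{m^2}.$$
Thus $z=(h-u)Q/m^2$ satisfies $z^2\le nz+1$, and $z\le n+1$ at the maximum point. Hence $(h-u)Q\le\sqrt e\,(n+1)m^2$ throughout $S_h$. ∎

## 5. Proof of Theorem A

The function $\log(\omega^n/dV)$ is invariant and pluriharmonic. Both it and its negative are nondecreasing along rays, so it is constant. After scaling $u$ and adding a constant, $u$ is a potential solving (9). Constants may now depend on $u$.

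### Completeness

By Proposition 5 and (3), outside a compact set,
$$d\le C\log u,\qquad|\mu|\ge\partial_ru\ge c\,u/\log u. \tag{11}$$
In particular $|\mu|$ is proper. Apply Propositions 6 and 7 at a point $x$ with $h=2u(x)$. Outside a compact set this gives
$$\big|\nabla|\mu|\big|_\omega^2\le\sum_j|V_j|_\omega^2\le Cu(\log u)^C\le C|\mu|^{4/3}.$$
So the proper function $|\mu|^{1/3}$ has bounded gradient outside a compact set. Hence the metric is complete.

### Volume growth

We remove the logarithmic losses by averaging over scales. Let $P_t=\{|\mu|<t\}$, which has volume $c_0t^n$ by Lemma 1. Let $U(t)$ be the mean of $u$ over $P_t$. By (4), the flow of $\nabla u$ maps $P_t$ onto $P_{e^st}$ and preserves normalized volume. In particular $U$ is nondecreasing. We claim that
$$\sum_{j=1}^pe^{-j}U(e^j)\le Cp\qquad\text{for all integers }p\ge1. \tag{12}$$

The proof uses the symmetry behind the weighted Monge–Ampère energy; compare [BW] for torus actions. Fix a smooth radial function $\chi:\mathfrak k\to[0,1]$, equal to $1$ on the ball of radius $\frac14$ and supported in the ball of radius $\frac12$. Fix $\beta\in(0,1)$. For $(a,b)\in[0,1]\times[\beta,1]$ put
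$$w=a\psi+bu,\qquad\Theta=\chi(\mu^w)(dd^cw)^n,\qquad I_\psi(a,b)=\int\psi\,\Theta,\qquad I_u(a,b)=\int u\,\Theta .$$

On the support of $\Theta$ we have $a\,\partial_r\psi+b\,\partial_ru\le\frac12$. By (11), this support lies in $\{d\le C(1+\log\frac1\beta)\}$. When $a=1$ it lies in $T_1$. The total mass of $\Theta$ is at most $c_0$, by Lemma 1 applied to $w$. Therefore
$$0\le I_\psi\le C\big(1+\log\tfrac1\beta\big),\qquad I_u(1,b)\le C.$$

For the metric $dd^cw$, the gradient of $\mu^w_{\xi_j}$ is $JV_j$. So the variation of $\Theta$ when $w$ varies in the direction of an invariant function $f$ is
$$\Big(\sum_j\partial_j\chi(\mu^w)\,(JV_j)f+\chi(\mu^w)\Delta f\Big)(dd^cw)^n=\operatorname{div}\big(\chi(\mu^w)\nabla f\big)(dd^cw)^n,$$
with all operators taken in that metric. Integration by parts gives
$$\partial_bI_\psi=-\int\langle\nabla\psi,\nabla u\rangle\,\Theta=\partial_aI_u .$$
By Green's formula on the rectangle,
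$$\int_\beta^1I_u(0,b)\,db=\int_\beta^1I_u(1,b)\,db+\int_0^1\big(I_\psi(a,\beta)-I_\psi(a,1)\big)da\le C\big(1+\log\tfrac1\beta\big).$$
On the other hand, $I_u(0,b)\ge4^{-n}c_0\,U(\frac1{4b})$. Substituting $t=\frac1{4b}$ and $\beta=\frac14e^{-p-1}$ gives $\int_1^{e^{p+1}}U(t)\,t^{-2}dt\le Cp$. Since $U$ is nondecreasing, (12) follows.

Now flow each point of $P_{e^k}$ backward along $\nabla u$ for time $k$. It ends in the relatively compact set $P_1$. A backward trajectory of duration one starting at $y$ has length
$$\int_0^1|\nabla u|\,ds\le\Big(\int_0^1|\nabla u|^2ds\Big)^{1/2}\le u(y)^{1/2}.$$
Hence the mean over $P_{e^k}$ of the length of the whole trajectory is at most $\ell_k=\sum_{j=1}^kU(e^j)^{1/2}$. By (12) and Cauchy–Schwarz,
$$\sum_{k=1}^pe^{-k/2}\ell_k\le C\sum_{j=1}^p\big(e^{-j}U(e^j)\big)^{1/2}\le Cp .$$

So $\ell_k\le Ce^{k/2}$ for infinitely many $k$. For these $k$, Markov's inequality shows that at least half of $P_{e^k}$ lies within distance $Ce^{k/2}$ of $o$. Since $\operatorname{Vol}(P_{e^k})=c_0e^{nk}$, the ball of radius $\rho$ about $o$ has volume at least $c\rho^{2n}$ along a sequence $\rho\to\infty$. The metric is complete and Ricci-flat, so the Bishop–Gromov inequality gives the same bound for all radii and all centres. ∎

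## 6. Proof of Theorem B and Corollary C

First let $M$ be irreducible symmetric or, more generally, primitive.

On a compact Hermitian manifold with smooth boundary, the Dirichlet problem for the complex Monge–Ampère equation, with smooth data and positive right-hand side, has a smooth strictly psh solution whenever it has a smooth strictly psh subsolution with the same boundary values [GL, Theorem 1.1]. On $\overline T_j$, a large multiple of $d^2-j^2$ is a subsolution of (9). So (9) has a solution on $\overline T_j$ vanishing on the boundary.

By uniqueness, this solution is invariant under $K$, under $\sigma$, and under the right action of the finite group $N_K(L)/L$, since all of these preserve $d$ and $dV$. Adding a constant gives a potential $u_j$. The following bounds are independent of $j$.

*Upper bound.* Let $1\le d(x)=\rho<j$ and $h=u_j(x)$. By Proposition 3(c), $R(h)\le\rho/\kappa$. By (3), $|\mu|\ge\kappa h/\rho$ on $\partial S_h$. The equality case of Lemma 1 gives
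$$c_0(\kappa h/\rho)^n\le\operatorname{Vol}(S_h)\le\operatorname{Vol}(T_{\rho/\kappa}).$$
Thus the $u_j$ are locally uniformly bounded. By convexity, so are their moment maps.

*Lower bound.* Let $2/\kappa<d(x)<j$ and $h=u_j(x)$. Proposition 3(c) gives $r(h)>2$. By Proposition 5,
$$d(x)\le C\log(2+u_j(x)).$$
Thus $\sup u_j\to\infty$, and for each $h$ the sets $\{u_j<h\}$ lie in a fixed compact set.

*Convergence.* Given a compact set $E$, choose $h$ with $u_j\le h-1$ on $E$ for all large $j$. Proposition 7 bounds the lengths of the fields $V_\xi$, $|\xi|=1$, on $E$ for the metrics $dd^cu_j$. These fields span the tangent spaces of $X$ over $\mathbb C$. So $dd^cu_j$ is locally uniformly bounded above, and by (9) also below.

The interior $C^{2,\alpha}$ estimate for solutions with bounded Laplacian [Wa] and Schauder theory now give a subsequence converging smoothly on compact sets. The limit $u$ is strictly psh, solves (9) on $X$, and has all the symmetries of the $u_j$. By (9), $dd^cu$ is Ricci-flat.

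In the general case (S), take on the universal cover the sum of positive multiples of these potentials on the irreducible factors $K_i^{\mathbb C}/L_i^{\mathbb C}$. The deck group lies in $\prod N_{K_i}(L_i)/L_i$, so the sum descends to $X$. This proves Theorem B.

For Corollary C, recall that an invariant metric on an isotropy irreducible space is unique up to scale. On a symmetric space it is unique up to one scale for each irreducible factor. So the multiples above can be chosen to induce the given metric on $M$. Theorem A gives completeness and Euclidean volume growth. ∎
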